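\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\dl}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\lm}{\lambda}
\newcommand{\sg}{\sigma}
\newcommand{\gm}{\gamma}
\newcommand{\tod}{\xrightarrow[n\to\infty]{d}}
\DeclareMathOperator{\SH}{SH}
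\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\piv}{piv}
\DeclareMathOperator{\var}{Var}

\title{The critical window of the homological phase transition in random complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the critical window of the Linial--Meshulam complex in every dimension $d\ge2$. When the $d$-simplices on $n$ vertices are inserted in random order, a single insertion takes the real shadow from order $n$ to order $n^{d+1}$, with explicit constants on both sides. This proves a conjecture of Linial and Peled. The first large cycle appears a geometric number of steps later and fills almost the whole core. The time of the jump satisfies a central limit theorem with explicit variance, and inside the window the rescaled top Betti number converges to the positive part of a normal variable. These results come from one estimate: the probability that a large cycle coexists with an incomplete shadow is smaller than any power of $1/n$.
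\end{abstract}

\section{Introduction}

This article studies the fluctuations of random simplicial complexes at their homological phase transition. For the Linial--Meshulam model \cite{LM06,MW09}, the first-order picture is known. The threshold for large top-dimensional cycles and the limiting Betti numbers were found in \cite{AL15,LP16}; see \cite{Me25,HK26} for persistent homology. Kanazawa, Trinh and Yogeshwaran \cite{KTY23} obtained normal approximations for statistics whose difference operators stabilize, local Betti numbers among them, and asked about global statistics such as the Betti numbers themselves. We treat the transition point, where stabilization fails and the limit is not normal. We begin with the two main consequences of our work, and then describe the general estimate behind them.

Fix $d\ge2$, and put $N\coloneqq\binom nd$ and $M\coloneqq\binom n{d+1}$. Give the $d$-simplices on $[n]$ independent weights, uniform on $[0,n]$. Let $Y(\lm)$ consist of the complete $(d-1)$-skeleton and the $d$-simplices of weight at most $\lm$. This is the Linial--Meshulam complex with parameter $\lm/n$. Let $Y_m$ be the complex with the $m$ lightest $d$-simplices. The \emph{shadow} $\SH(Y)$ is the set of $d$-simplices outside $Y$ whose insertion increases $\beta_d(Y)=\dim H_d(Y;\R)$. A graph has a shadow of positive density exactly when it has a giant component, and the shadow plays the role of the giant component in higher dimensions.

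Let $t_*$ be the root in $(0,1)$ of $(d+1)(1-t)+(1+dt)\log t=0$, and set
\[
\lm_*\coloneqq\frac{-\log t_*}{(1-t_*)^d},\quad s_*\coloneqq(1-t_*)^{d+1},\quad \mu_*\coloneqq\frac{\lm_*s_*}{d+1},\quad v_*\coloneqq1-t_*^2+2t_*\log t_*.
\]
Linial and Peled \cite{LP16} showed that the limiting density of $\SH(Y(\lm))$ jumps from $0$ to $s_*$ at $\lm_*$. This confines the transition to $o(n^d)$ steps of the process $(Y_m)$. They conjectured that the shadow in fact goes from size $O(n)$ to size $\Theta(n^{d+1})$ in \emph{one} step; see \cite{LP17} and the discussion in \cite{KLNP20}. Our first theorem proves this. Let $J_n$ be the first $m$ with $|Y_m\cup\SH(Y_m)|\ge s_*M/2$, where we count $d$-simplices, and let $\Lambda_n$ be the weight of the $J_n$-th simplex. Random $o(1)$ terms tend to zero in probability, and w.h.p.\ means with probability tending to one.

\begin{thm}\label{thm:jump}
For every $d\ge2$,
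\[
|\SH(Y_{J_n-1})|=\Bigl(\frac{\lm_*^{d+1}}{(d+1)!}+o(1)\Bigr)n
\quad\text{and}\quad
|\SH(Y_{J_n})|=(s_*+o(1))\binom n{d+1}.
\]
Let $T_n$ be the first $m$ for which $Y_m$ has a $d$-cycle outside the span of the boundaries of $(d+1)$-simplices that it contains. Then $\P(T_n-J_n=k)\to s_*(1-s_*)^{k-1}$ for every $k\ge1$. Every such cycle of $Y_{T_n}$ has $(\mu_*+o(1))N$ simplices, which is a proportion $1-o(1)$ of the core of $Y_{T_n}$.
\end{thm}

Here the core is what remains after all possible collapses. Although the transition takes one step, its location is random.

\begin{thm}\label{thm:window}
Let $\bar m_n$ and $\bar\lm_n$ be medians of $J_n$ and $\Lambda_n$. Then $\bar\lm_n\to\lm_*$,
\[
\frac{J_n-\bar m_n}{\sqrt N}\tod\cN\Bigl(0,\frac{v_*}{s_*^2}-\frac{\lm_*}{d+1}\Bigr),
\qquad
\sqrt N(\Lambda_n-\bar\lm_n)\tod\cN\Bigl(0,\frac{(d+1)^2v_*}{s_*^2}\Bigr),
\]
and both variances are positive. Moreover, for every $x\in\R$ and a standard normal variable $\xi$,
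\[
\frac{\beta_d\bigl(Y(\bar\lm_n+x/\sqrt N)\bigr)}{\sqrt N}\tod\max\Bigl\{0,\ \frac{s_*x}{d+1}+\sqrt{v_*}\,\xi\Bigr\}.
\]
\end{thm}

For $d=2$, we have $\lm_*\approx2.754$, $s_*\approx0.689$ and $\mu_*\approx0.633$, and the first variance is about $0.103$. The theorems also describe the minimal spanning acycle. Kruskal's algorithm rejects a simplex exactly when it lies in the current shadow, so it rejects only a tight number of simplices up to time $J_n$ and then immediately starts rejecting at rate $s_*$.

We now turn to the general estimate and its proof. Theorem~\ref{thm:main} says that, apart from an event of superpolynomially small probability, a complex near the threshold with one large cycle already has its full shadow. Such precision is needed because Theorem~\ref{thm:jump} has to control every one of the $M$ simplices. The local weak convergence used in \cite{LP16} gives ranks only up to $o(N)$. Finer results on ranks are known for random XORSAT \cite{PS16} and for sparse random graphs \cite{GKSS24}. They use configuration models, which are not available for complexes. The giant component studied in \cite{DK26} is defined by connectivity and belongs to a different transition.

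The proof has two parts. First, a space of large cycles of sufficiently high, but bounded, dimension covers almost the whole core (Theorem~\ref{thm:cover}). This is a first moment argument related to the entropy inequalities of \cite{BS18}, with weak regularity \cite{FK99} in place of a configuration model. It needs the fact that proper parts of the critical core have many more $(d-1)$-simplices than $d$-simplices. Statements of this type are known for random hypergraphs \cite{FP12}, and we deduce ours from the matching formula of \cite{BLS13}.

Second, we count triangulated balls inside the cycles. If the cycles cover the core, then balls of all sizes occur in them with their natural frequencies. On average, therefore, inserting a long random ball is as likely to create a cycle as inserting a short one. If the shadow is incomplete, however, a Littlewood--Offord inequality makes the long ball much less likely to do so. The comparison of a long random sum with a shorter one is adapted from Kahn, Koml\'os and Szemer\'edi \cite{KKS95}, and uses the method of Hal\'asz \cite{Ha77}.

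Section~\ref{sec:model} sets up the notation and states the general results. Theorems~\ref{thm:jump} and~\ref{thm:window} are derived from them in Section~\ref{sec:appl}, and the general results are proved in Section~\ref{sec:proofs}.

\section{Model and main results}\label{sec:model}

\subsection{Preliminaries on random complexes}

From now on, \emph{simplex} means a $d$-simplex $\tau$ and \emph{face} means a $(d-1)$-simplex $\sg$. We identify a complex with its set of simplices. For a set $X$ of simplices, $\Gamma(X)$ is the set of their faces. The degree of a face is the number of simplices containing it, and a face of degree zero is \emph{isolated}. Two simplices are adjacent if they share a face. Distances and connectedness refer to this adjacency. The letter $C$ denotes constants depending only on $d$. By the Kruskal--Katona theorem,
\begin{equation}\label{eq:KK}
\#\{\tau\colon\Gamma(\{\tau\})\subset D\}\le C|D|^{(d+1)/d}\quad\text{for every set $D$ of faces.}
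\end{equation}

Chains have rational coefficients, which gives the same ranks as real coefficients. Let $Z(Y)$ be the space of $d$-cycles of $Y$, and $B(Y)$ the space of boundaries of its $d$-chains. Put
\[
\cl(Y)\coloneqq\{\tau\colon\partial\tau\in B(Y)\}=Y\cup\SH(Y)\quad\text{and}\quad s(Y)\coloneqq|\cl(Y)|/M.
\]
A \emph{circuit} is a minimal support of a nonzero cycle. We use the same word for the cycle, which is unique up to a scalar. Every cycle is a combination of circuits contained in its support. A \emph{sphere} is the boundary of a $(d+1)$-simplex. We write $D_\tau f(Y)\coloneqq f(Y+\tau)-f(Y-\tau)$.

\begin{df}
Let $R(Y)$ be obtained from $Y$ by deleting all simplices that have a face of degree one, and let $\core(Y)\coloneqq\bigcap_rR^r(Y)$. A face $\sg$ is \emph{$r$-anchored} if it is not isolated after $r$ rounds of this pruning in which $\sg$ itself never causes a deletion.
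\end{df}

The map $R$ is monotone, and all cycles lie in the core. Suppose that $\lm_n\to\lm$ and that we explore $Y(\lm_n)$ to a bounded depth from finitely many distinct faces. W.h.p.\ every simplex found brings a new vertex, so the neighbourhoods converge to independent Poisson $d$-trees, in which each face has a Poisson$(\lm)$ number of further simplices \cite{ALLM13,LP16}. Hence a face is $r$-anchored with limiting probability $\alpha_r$, where
\[
\alpha_{-1}=1\quad\text{and}\quad\alpha_r=1-\exp(-\lm\alpha_{r-1}^d),
\]
and $\P(\tau\in R^{r+1}(Y(\lm_n)+\tau))\to\alpha_r^{d+1}$. The numbers $\alpha_r$ decrease to the largest root $\alpha(\lm)$ of $x=1-e^{-\lm x^d}$. This equation has at most two positive roots, since $-x^{-d}\log(1-x)$ is strictly convex. At $\lm_*$ it has two, and the larger is $\alpha\coloneqq1-t_*$ (see Section~\ref{ssec:hall}). In particular, $\alpha(\cdot)$ is continuous at $\lm_*$. With $\vartheta\coloneqq-\log t_*=\lm_*\alpha^d$, the equation defining $t_*$ reads
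\begin{equation}\label{eq:crit}
\mu_*=\frac{\vartheta\alpha}{d+1}=\alpha-\vartheta t_*.
\end{equation}

\begin{thm}[Linial and Peled \cite{LP16}]\label{thm:LP}
For fixed $\lm<\lm_*$, w.h.p.\ $Z(Y(\lm))$ is spanned by spheres and $|\SH(Y(\lm))|=O(n)$. For fixed $\lm>\lm_*$, we have $s(Y(\lm))\to\alpha(\lm)^{d+1}$ in probability.
\end{thm}

A quantity is \emph{negligible} if it is $O(n^{-A})$ for every $A$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. The next two lemmas are proved in Section~\ref{ssec:lemmas}. The second is a quantitative version of the theorem on small cores in \cite{ALLM13}.

\begin{lem}\label{lem:conc}
Let $Y=Y(\lm_n)$ with $\lm_n\to\lm\in(0,\lm_*+1]$, and let $\Delta$ be the maximum degree plus two. Each of the following holds w.o.p.
\begin{enumerate}
\item $\Delta\le\log n$ and $\sum_\sg\deg(\sg)^2\le CN$. In particular, $|Y|\le CN$.
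\item $|f(Y)-\E f(Y)|\le N^{2/3}$, for a given statistic $f$ with $|D_\tau f|\le\Delta^{O(1)}$.
\item Fix $k$ properties of a face, each determined by a neighbourhood of bounded radius, with limiting probabilities $q_1,\dots,q_k$. Uniformly over distinct $(d-2)$-simplices $\zeta_1,\dots,\zeta_k$, there are $(q_1\cdots q_k+o(1))n$ vertices $y$ such that $\zeta_i\cup\{y\}$ has the $i$-th property for every $i$.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:gap}
There is $\dl_0=\dl_0(d)>0$ with the following property. Call a circuit \emph{small} if it has at most $\dl_0N$ simplices, and \emph{large} otherwise. Let $\lm_n\le\lm_*+1$. In $Y(\lm_n)$, the expected number of spheres is $O(1)$, and the expected total size of the other small circuits is $O(1/n)$. W.o.p., every small circuit has at most $\sqrt{\log n}$ simplices, and the union of the small circuits has size $n^{o(1)}$.
\end{lem}

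Let $Z_0(Y)$ be the span of the small circuits of $Y$, and put $b(Y)\coloneqq\dim Z(Y)/Z_0(Y)$.

\subsection{Main results}

In both theorems, $Y=Y(\lm_n)$ for an arbitrary sequence $\lm_n\to\lm_*$.

\begin{thm}\label{thm:main}
For every $\dl>0$, the probability that $Y$ has a large circuit and $s(Y)\le s_*-\dl$ is negligible.
\end{thm}

\begin{thm}\label{thm:cover}
For every $\dl>0$ there is $L$ such that, w.o.p., every $L$-dimensional subspace $W\subset Z(Y)$ with $W\cap Z_0(Y)=0$ satisfies $|\supp W|\ge(\mu_*-\dl)N$. Here $\supp W$ is the union of the supports of the cycles in $W$.
\end{thm}

\begin{rem}
The proof of Theorem~\ref{thm:main} needs characteristic zero (see Lemma~\ref{lem:halasz}), and we make no claim about finite fields or about the torsion burst studied in \cite{KLNP20}. Also, we locate the medians in Theorem~\ref{thm:window} only to first order.
\end{rem}

\section{Applications}\label{sec:appl}

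By Theorem~\ref{thm:LP}, we can fix $\eps_n\to0$ with $\eps_n\ge1/\log n$ such that $|\Lambda_n-\lm_*|<\eps_n$ w.h.p. Put
\[
I_n\coloneqq\{m\colon|mn/M-\lm_*|\le2\eps_n\}\quad\text{and}\quad Y^\pm\coloneqq Y(\lm_*\pm3\eps_n).
\]
W.h.p., $J_n\pm\lceil\sqrt N\rceil\in I_n$ and $Y^-\subset Y_m\subset Y^+$ for all $m\in I_n$. Monotonicity, Theorem~\ref{thm:LP} and Lemma~\ref{lem:conc}(2), applied to $|R^r(Y^+)|$, give
\begin{equation}\label{eq:upper}
s(Y^+)\le s_*+o(1)\quad\text{and}\quad|\core(Y^+)|\le(\mu_*+o(1))N.
\end{equation}

\subsection{The one-step jump - Proof of Theorem~\ref{thm:jump}}

\emph{Simplices that close a large circuit.} Let $\cE$ be the set of complexes described in Theorem~\ref{thm:main}. The complex $Y(mn/M)$ has exactly $m$ simplices with probability at least $1/(M+1)$. As the theorem holds for every sequence $\lm_n\to\lm_*$, it follows that $\P(Y_m\in\cE)$ and
\[
\P(Y_m+\tau\in\cE\text{ for some }\tau\notin Y_m)\le M\,\P(Y_{m+1}\in\cE)
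\]
are negligible, uniformly in $m\in I_n$. Inserting a simplex of the shadow does not change $s$. So w.h.p., for all $m\in I_n$,
\begin{equation}\label{eq:dichotomy}
\text{if $Y_m+\tau$ has a large circuit for some $\tau\in\cl(Y_m)$, then $s(Y_m)>s_*-\dl$.}
\end{equation}

\emph{Simplices that close a small circuit.} Let $p$ be the parameter of $Y^+$. The expected number of $\tau$ that lie in a small circuit of $Y^++\tau$ other than a sphere equals $p^{-1}$ times the expected number of simplices of $Y^+$ in such circuits. By Lemma~\ref{lem:gap}, this is $O(1)$.

A simplex $\tau$ closes a sphere if the complex contains a cone over $\partial\tau$. The expected number of cones in $Y^\pm$ is $(1+o(1))\lm_*^{d+1}n/(d+1)!$. The expected number of pairs of cones with a common simplex or a common base is $O(1)$, as is the expected number of spheres. By Chebyshev's inequality and monotonicity, uniformly in $m\in I_n$, the number of $\tau\notin Y_m$ that lie in a small circuit of $Y_m+\tau$ is
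\begin{equation}\label{eq:cones}
(1+o(1))\lm_*^{d+1}n/(d+1)!.
\end{equation}

\emph{The jump.} Take $\dl<s_*/2$. By \eqref{eq:dichotomy}, $Y_{J_n-1}$ has no large circuit and no simplex closes one, so the size of its shadow is \eqref{eq:cones}. The shadow of $Y_{J_n}$ is much larger than \eqref{eq:cones}. Hence some simplex closes a large circuit, and $s(Y_{J_n})>s_*-\dl$. Together with \eqref{eq:upper}, this proves the first assertion.

The $J_n$-th simplex changes $s$, so it creates no cycle, and $Y_{J_n}$ has no large circuit. W.h.p.\ all small circuits of $Y^+$ are spheres, and we may redefine $T_n$ as the first time with a large circuit. At each time in $I_n$ after $J_n$, the new simplex closes a large circuit with conditional probability $s_*+o(1)$. This gives the geometric law.

\emph{The first large cycle.} Let $\piv(Y)$ be the number of simplices that belong to all large circuits of $Y$, and zero if there is no large circuit. Let $\cF$ be the set of complexes $Y$ for which at least $(s_*-\dl)M$ simplices $\tau\in\SH(Y)$ lie in no small circuit of $Y+\tau$. W.h.p., $T_n\in I_n$ and $Y_{T_n}\in\cF$. Given $Y_m$, its last simplex is uniform, so
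\begin{equation}\label{eq:flux}
1-o(1)=\sum_{m\in I_n}\P(T_n=m,\ Y_m\in\cF)=\E\sum_{m\in I_n}\frac{\piv(Y_m)}m\1\{Y_m\in\cF\}.
\end{equation}
The sequence $\piv(Y_m)$ is nonincreasing for $m\ge T_n$. It drops to zero when we insert a simplex $\tau$ as in the definition of $\cF$. Indeed, if $\tau'$ lies in a circuit of $Y_m$, then $\tau\in\cl(Y_m-\tau')$, so $\tau$ closes a large circuit that avoids $\tau'$. Given the process up to time $T_n$, the last sum in \eqref{eq:flux} therefore has at most $1/(s_*-\dl)$ nonzero terms on average. Since $s_*m\sim\mu_*N$ on $I_n$ and $\dl$ is arbitrary,
\[
\E[\piv(Y_{T_n});\ T_n\in I_n]\ge(\mu_*-o(1))N.
\]
On this event $\piv(Y_{T_n})\le CN$, and w.h.p.\ $\piv(Y_{T_n})\le|\core(Y^+)|$. By \eqref{eq:upper}, $\piv(Y_{T_n})/N\to\mu_*$ in probability. A cycle outside $Z_0(Y_{T_n})$ contains a large circuit and lies in the core, and the theorem follows.\qed

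\subsection{The critical window - Proof of Theorem~\ref{thm:window}}

Write $\beta(\lm)\coloneqq\beta_d(Y(\lm))$. The variable $\beta_d(Y_{J_n})$ is tight, and the later increments of $\beta_d$ have conditional mean $s_*+o(1)$. On an interval of $o(N)$ steps, Doob's inequality bounds the martingale errors by $o(\sqrt N)$. The same holds for the centred increments of $|Y(\lm)|$. Thus, uniformly in $|\lm-\lm_*|\le3\eps_n/2$,
\begin{equation}\label{eq:linear}
\begin{split}
\beta(\lm)&=(s_*+o(1))(|Y(\lm)|-J_n)_++o(\sqrt N)\\
&=\Bigl(\frac{s_*}{d+1}+o(1)\Bigr)N(\lm-\Lambda_n)_++o(\sqrt N).
\end{split}
\end{equation}
We read off the law of the jump from the Betti number just after it, where the add-one cost is local again. The martingale method is that of \cite{PY01}. Correlated copies are used in a similar way in \cite{CCM24} to compute a variance.

\begin{lem}\label{lem:CLT}
Suppose that $\lm_n\to\lm_*$ and $\P(\Lambda_n\le\lm_n)\to1$. After centring by the mean and dividing by $\sqrt N$, the pair $(\beta(\lm_n),|Y(\lm_n)|)$ converges to a normal vector with the positive definite covariance matrix
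\[
\begin{pmatrix}v_*&\mu_*\\\mu_*&\lm_*/(d+1)\end{pmatrix}.
\]
\end{lem}

\begin{proof}
Let $Y=Y(\lm_n)$ and $p=\lm_n/n$. Reveal the simplices in the order of independent uniform marks $u_\tau\in[0,1]$. Let $\cF_\tau$ be generated by all marks and by the states of the simplices preceding $\tau$, and put $A_\tau\coloneqq\E[D_\tau\beta_d\mid\cF_\tau]$. For $a,a'\in\R$, the centred variable $a\beta_d(Y)+a'|Y|$ is the sum of the bounded martingale differences $(\1\{\tau\in Y\}-p)(aA_\tau+a')$. By the martingale CLT, it suffices to find the limits in probability of $M^{-1}\sum_\tau A_\tau$ and $M^{-1}\sum_\tau A_\tau^2$.

We have $D_\tau\beta_d\le\chi^r_\tau\coloneqq\1\{\tau\in R^{r+1}(Y+\tau)\}$. The two means tend to $s_*$, by Theorem~\ref{thm:jump}, and to $\alpha_r^{d+1}$. So we may replace $A_\tau$ by $A^r_\tau\coloneqq\E[\chi^r_\tau\mid\cF_\tau]$, with an $L^1$ error that vanishes as $n\to\infty$ and then $r\to\infty$. For disjoint $\tau,\tau'$, the mixed moments of $A_\tau^r$ and $A_{\tau'}^r$ are probabilities of local events in finitely many conditionally independent completions of the revealed states. In the union of these completions, the two neighbourhoods are asymptotically independent. Hence both averages concentrate.

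Their limits are $s_*$ and $\int_0^1\gm(u)^{d+1}du$. Here $\gm(u)$ is the probability that a face is anchored for all $r$ in both of two Poisson $d$-trees that share simplices at rate $\lm_*u$. The number of simplices that anchor the face in at least one tree is Poisson with mean $2\vartheta-\lm_*u\gm^d$, so
\[
\gm=1-2t_*+t_*^2\exp(\lm_*u\gm^d).
\]
The right-hand side is strictly convex in $\gm$, and at $u=1$, $\gm=\alpha$ it equals $\alpha$ and has slope at most one. So the root in $[0,\alpha]$ is unique, and it increases from $\alpha^2$ to $\alpha$. Integration by parts and \eqref{eq:crit} give
\[
\frac{\lm_*}{d+1}\int_0^1\gm(u)^{d+1}du=\mu_*-\int_{\alpha^2}^{\alpha}\log\frac{\gm-1+2t_*}{t_*^2}\,d\gm=\mu_*-\vartheta t_*+\alpha t_*=v_*.
\]
Since $pM/N\to\lm_*/(d+1)$, the matrix is as stated. It is positive definite because $\gm(u)^{d+1}>s_*^2$ for $u>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:window}]
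Let $\lm'<\lm''$ be the $\eps$- and $(1-\eps)$-quantiles of $\Lambda_n$. By \eqref{eq:linear}, each of the events
\[
\beta(\lm'')\le\sqrt N\quad\text{and}\quad\beta(\lm'')\ge N(\lm''-\lm')/C-\sqrt N
\]
has probability at least $\eps-o(1)$. The Efron--Stein inequality gives $\var\beta(\lm'')\le CN$, and so $\lm''-\lm'=O(N^{-1/2})$. Thus $\sqrt N(\Lambda_n-\bar\lm_n)$ is tight.

Take $\lm_n=\bar\lm_n+x_n/\sqrt N$, where $x_n\to\infty$ sufficiently slowly. Then Lemma~\ref{lem:CLT} applies, and \eqref{eq:linear} becomes
\[
J_n=|Y(\lm_n)|-\frac{\beta(\lm_n)}{s_*}+o(\sqrt N),\qquad
\Lambda_n=\lm_n-\frac{(d+1)\beta(\lm_n)}{s_*N}+o(N^{-1/2}).
\]
This gives both normal limits with some deterministic centring, which may then be replaced by the median. The last assertion follows from \eqref{eq:linear}.
\end{proof}

\section{Proofs}\label{sec:proofs}

We first prove the two preliminary lemmas. We then prove Theorem~\ref{thm:main} assuming Theorem~\ref{thm:cover}, and Theorem~\ref{thm:cover} assuming a combinatorial lemma, which is proved last. Throughout, $Y=Y(\lm_n)$ and $p=\lm_n/n$.

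\subsection{Proof of Lemmas~\ref{lem:conc} and~\ref{lem:gap}}\label{ssec:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:conc}]
The bound on $\Delta$ is a binomial tail estimate, and it shows that each fixed moment of $\Delta$ is $n^{o(1)}$. The moment form of the Efron--Stein inequality \cite{BBLM05} gives, for $q\ge2$,
\[
\|f-\E f\|_q\le C\sqrt q\,\|\sqrt V\|_q,\qquad V\coloneqq\sum_{\tau\in Y}(D_\tau f)^2+p\sum_{\tau\notin Y}(D_\tau f)^2.
\]
In (2) we have $V\le N\Delta^{O(1)}$, and Markov's inequality with large $q$ applies. This also covers $\sum_\sg\deg(\sg)^2$. The count in (3) is affected only by simplices near the $O(n)$ faces $\zeta_i\cup\{y\}$. At most $n\Delta^{O(1)}$ of these simplices are present and at most $n^2\Delta^{O(1)}$ are absent. Hence $V\le n\Delta^{O(1)}$, and w.o.p.\ the count is within $n^{2/3}$ of its mean. The mean is given by local convergence, and there are polynomially many choices of the $\zeta_i$.
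\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gap}]
A circuit $X$ is connected and has no face of degree one. Choose a minimal $S\subset X$ such that the incidence graph between $S$ and $\Gamma(X)$ is connected. We claim that
\begin{equation}\label{eq:leaves}
|S|\le3(d+1)|X\setminus S|.
\end{equation}
By minimality, every $\tau\in S$ is a cut vertex of this graph. Two simplices share at most one face, so a block that is not a bridge contains at least three simplices, and has degree at least three in the block--cut tree. Consequently, the leaves of that tree correspond to faces of degree one in $S$. Each of these lies in a simplex of $X\setminus S$. Every $\tau\in S$ either has degree $d+1\ge3$ in the tree or belongs to a block that is not a bridge. In a tree, the degrees that are at least three sum to at most three times the number of leaves. This proves \eqref{eq:leaves}.

There are at most $n^d(Cn)^k$ connected sets of $k$ simplices. Since $\Gamma(X)=\Gamma(S)$, the bound \eqref{eq:KK} limits the choice of $X\setminus S$. The expected number of circuits of size $m\le\dl_0N$ is therefore at most
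\[
\sum_{j\ge m/(3d+4)}n^dC^m\binom{Cm^{(d+1)/d}}jp^j\le n^d\bigl(C(m/N)^\kappa\bigr)^m,\qquad\kappa\coloneqq\frac1{d(3d+4)}.
\]
Fix $\dl_0$ with $C\dl_0^\kappa\le1/2$. For every $A$ there is $m_0$ such that the circuits with $m_0<m\le\dl_0N$ have expected total size $O(n^{-A})$. In particular, w.o.p.\ no small circuit has more than $\sqrt{\log n}$ simplices.

For bounded sizes, note that every vertex of a circuit lies in at least $d+1$ of its simplices, with equality only if its link is the boundary of a $d$-simplex. So a circuit with $m$ simplices has at most $m$ vertices, with equality only for a sphere. This gives the two expectations. As the expected number of small circuits is $O(1)$, there are $k$ disjoint ones with probability at most $C^k/k!$. W.o.p., then, a maximal disjoint family has at most $\log n$ members. All small circuits lie within distance $\sqrt{\log n}$ of this family, and $\Delta\le\log n$, so their union has size $n^{o(1)}$.
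\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

In this subsection, anchored means $r$-anchored, for an integer $r$ to be fixed later. A complex is \emph{typical} if it has the finitely many properties used below that have been shown to hold w.o.p. Constants implied by $O(\cdot)$ and $\Omega(\cdot)$ may depend on all fixed parameters.

\begin{df}
A \emph{template} is a finite set $V$ in which some $d$-subsets are marked \emph{inner} and some others \emph{outer}. Given $Y$, the \emph{weight} of a map $x\colon V\to[n]$ is
\[
\prod_{\sg\text{ inner}}e^{\lm_*}\1\{x(\sg)\text{ is an isolated face}\}\prod_{\sg\text{ outer}}\alpha_r^{-1}\1\{x(\sg)\text{ is an anchored face}\}.
\]
The \emph{mass} of a set of maps is $n^{-|V|}$ times the sum of their weights. A map is \emph{admissible} if it is injective and has nonzero weight.
\end{df}

Weights are bounded uniformly in $r$. Placing vertices one at a time and using Lemma~\ref{lem:conc}(3), we obtain the following for typical $Y$.
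\begin{itemize}
\item[(E)] Place some of the vertices injectively. The product of the factors that involve the other vertices has average $1+o(1)$ over their positions, uniformly in the given placement.
\end{itemize}

A \emph{stacked ball} $\sT$ is built from one simplex by repeatedly gluing a simplex with a new vertex to a face of degree one. It has $|\sT|+d$ vertices. We make it a template by marking the faces of degree two inner and those of degree one outer. Let $[\sT]$ be the signed sum of its simplices whose boundary vanishes on the inner faces. A map $x$ is \emph{null} if $\partial x[\sT]\in B(Y)$. We write $Y\pm x$ for the result of inserting or deleting the simplices $x(\sT)$.

Let $|\sT|\ge2$. A \emph{copy} of $\sT$ in $Y$ is a map $x$ with $x(\sT)\subset Y$ that is admissible for $Y-x$. Its inner faces have degree two in $Y$. So a copy is determined by the image of one simplex, and every cycle restricts on it to a multiple of $x[\sT]$. In particular, a copy lies in a cycle exactly when it is null for $Y-x$. As its outer faces are anchored, every copy lies in $R^r(Y)$.

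Inserting $|\sT|$ simplices multiplies the probability of a complex by $(p/(1-p))^{|\sT|}$. Hence, for every set $\cE$ of pairs,
\begin{equation}\label{eq:mecke}
\E\,\#\{\text{copies }x\colon(Y-x,x)\in\cE\}=N_\sT\,\E\,\mathrm{mass}\{\text{injective }x\colon(Y,x)\in\cE\}.
\end{equation}
Here $N_\sT$ is deterministic and of order $N$, uniformly in $r$. By (E) and Lemma~\ref{lem:conc}(2), w.o.p.\ there are $(1+o(1))N_\sT$ copies.

\begin{lem}\label{lem:copies}
Fix $\sT$ with $|\sT|\ge2$. For all sufficiently large $r$ and $L$, the following hold w.o.p.
\begin{enumerate}
\item For every $L$-dimensional $W\subset Z(Y)$ with $W\cap Z_0(Y)=0$, at least half of the copies of $\sT$ lie in $\supp W$.
\item Every large circuit contains a copy of $\sT$.
\end{enumerate}
\end{lem}

\begin{proof}
Given $\eps>0$, we have $|R^r(Y)|\le(\mu_*+\eps)N$ for large $r$. By Theorem~\ref{thm:cover}, for large $L$ at most $2\eps N$ simplices of $R^r(Y)$ lie outside $\supp W$. Each simplex belongs to boundedly many copies, and (1) follows.

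For (2), suppose that it fails with probability at least $n^{-a}$ along a subsequence, where $a$ is a positive integer. Put $\ell=4(a+1)$. Call an $\ell$-tuple $\boldsymbol\tau$ of distinct simplices outside $Y$ \emph{successful} if $Y+\boldsymbol\tau$ has a large circuit that contains $\boldsymbol\tau$ and contains no copy of $\sT$ in $Y+\boldsymbol\tau$. A large circuit contains $\Omega(N^\ell)$ tuples, and $pM=O(N)$. Arguing as for \eqref{eq:mecke}, we see that a uniform tuple independent of $Y$ is successful with probability $\Omega(n^{-a})$. By Jensen's inequality, $2L$ independent uniform tuples are all successful with probability at least $n^{-2L(a+1)}$.

Let $Y^*$ be the union of $Y$ and these tuples. Its law has polynomially bounded density with respect to that of $Y$, so it is typical w.o.p. Work on the event that no entry lies in $Y$. Call an entry \emph{bad} if it equals another entry or lies in a small circuit of $Y^*$. An entry repeats an earlier one with probability $O(n^{-3})$, and each repetition makes at most two entries bad. Given $Y^*$ and the pattern of repetitions, the distinct entries form a uniform sequence of simplices of $Y^*$. By Lemma~\ref{lem:gap}, each then lies in a small circuit with conditional probability at most $n^{-2+o(1)}$. So the probability of $L\ell$ or more bad entries is at most $n^{-L\ell}=n^{-4L(a+1)}$.

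Consequently, there is an outcome in which $Y^*$ is typical, all tuples are successful, and at least $L$ of them have an entry that is not bad. Each of the corresponding $L$ circuits has a simplex that lies neither in the others nor in a small circuit. They therefore span a space $W$ to which (1) applies in $Y^*$. Among the $\Omega(N)$ copies in $\supp W$, choose one at distance more than $r+2$ from all entries. It lies in one of the $L$ circuits, and it is also a copy in the corresponding complex $Y+\boldsymbol\tau$. This is a contradiction.
\end{proof}

We now define the balls to be compared. A \emph{trunk} is a stacked ball with some distinguished outer faces, its \emph{ports}, such that no simplex contains vertices of two different ports. Trunks with any number of ports exist: to each of several outer faces of a stacked ball, attach a chain of $d$ simplices that replaces its vertices one by one.

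Let $\sH_1$ be a simplex with one face chosen as its root. To obtain $\sH_{i+1}$, take a trunk with $d+2$ ports, choose one as the root, and glue $\sH_i$ by its root to each of the others. The \emph{short ball} $\sS_i$ consists of two halves isomorphic to $\sH_i$, glued along their roots. The \emph{long ball} $\sL_{i,K}$ is a trunk with $K$ ports, each carrying $\sH_i$.

Let $Q$ be the space of $(d-1)$-chains modulo $B(Y)$. For an ordered face $\sg$, consider the injective maps $x$ of $\sH_i$ that send the root to $\sg$. Give each of them $n^{-|\sH_i|}$ times its weight, with the factor of the root omitted. Let $\nu^i_\sg$ be the image of this measure under $x\mapsto\partial x[\sH_i]\in Q$. By (E), its total mass is $1+o(1)$. Write $\langle F(\sg)\rangle\coloneqq n^{-d}e^{\lm_*}\sum F(\sg)$, with the sum over ordered isolated faces, and define
\[
\rho_0\coloneqq1\quad\text{and}\quad\rho_i=\rho_i(Y)\coloneqq\bigl\langle\|\nu_\sg^i\|_2^2\bigr\rangle.
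\]
Thus $\rho_i$ is the mass of the null maps of $\sS_i$ that are injective on each half.

\begin{lem}\label{lem:rho1}
\begin{enumerate}
\item For typical $Y$, we have $s(Y)\ge s_*-C(1-\rho_1(Y))-o(1)$, with $C$ independent of $r$.
\item Suppose that $Y$ has degrees at most $2\log n$. Let $x$ be an injective null map of a fixed stacked ball whose inner faces are sent to isolated faces. Then $|\rho_1(Y+x)-\rho_1(Y)|\le n^{-1/2}$ for large $n$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write $*$ for the join of oriented chains. The ball $\sS_1$ is a bipyramid, with $[\sS_1]$ of the form $(u-u')*\sg$. For vertices $a,a',y$ and a $(d-2)$-simplex $\zeta$,
\[
2\,a*a'*\zeta=(a-y)*a'*\zeta+(a-a')*y*\zeta+(y-a')*a*\zeta.
\]
For each of the three terms $(u-u')*\sg$, with $\sg=w_1*\dots*w_d$, introduce new vertices $w_1',\dots,w_d'$. The cross-polytope $(w_1-w_1')*\dots*(w_d-w_d')$ is a cycle. Hence $\partial((u-u')*\sg)$ is a signed sum of the chains $\partial((u-u')*\sg')$, where $\sg'$ runs over its other $2^d-1$ faces.

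Form a template on all these vertices, marking the faces $\sg'$ inner and all other $d$-subsets outer. If the image of $a*a'*\zeta$ is not in $\cl(Y)$, then one of the bipyramids $(u-u')*\sg'$ is not null. Such maps have mass at most $C(1-\rho_1)+o(1)$. By (E), the simplices with all faces anchored have density $\alpha_r^{d+1}+o(1)\ge s_*-o(1)$, and a proportion at most $C(1-\rho_1)+o(1)$ of them lie outside $\cl(Y)$.

(2) Consider a bipyramid whose faces are at distance more than $r+2$ from $x$ in $Y+x$. It has the same weight in both complexes. A chain of $Y+x$ that fills its boundary restricts on $x$ to a multiple of $x[\sT]$, whose boundary is in $B(Y)$. So it is null in both complexes or in neither. The other bipyramids have mass at most $n^{-1+o(1)}$.
\end{proof}

Next we show that a null short ball usually creates a large cycle. Let $Y'\supset Y$ have degrees at most $2\log n$, and let $U$ be a set of $O(1)$ vertices. A map of $\sS_i$ is \emph{clean} if it is injective, avoids $U$, and no two of its outer faces are joined by a path of at most $\sqrt{\log n}$ simplices of $Y'$.

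\begin{lem}\label{lem:clean}
For typical $Y$ and $i\ge1$, the clean null maps of $\sS_i$ have mass at least $\rho_i-n^{-1/2}\rho_{i-1}$. If $x$ is such a map, its inner faces are isolated in $Y'$, and all small circuits of $Y'+x$ have at most $\sqrt{\log n}$ simplices, then $b(Y'+x)=b(Y')+1$.
\end{lem}

\begin{proof}
The maps that are not clean form a union of $O(1)$ events. Each depends on the positions of at most $2d$ vertices and has probability at most $n^{-1+o(1)}$ for a uniform map. This settles the first assertion for $i=1$.

For $i\ge2$, the ball $\sS_i$ contains $2d+2$ vertex-disjoint pieces isomorphic to $\sH_{i-1}$. For a given event, choose two pieces that avoid the vertices on which it depends. Fix all positions except those of the non-root vertices of these two pieces, and let $\sg,\sg'$ be the images of their roots. By the Cauchy--Schwarz inequality, the null completions have mass at most
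\[
\|\nu_\sg^{i-1}\|_2\|\nu_{\sg'}^{i-1}\|_2\le\tfrac12\bigl(\|\nu_\sg^{i-1}\|_2^2+\|\nu_{\sg'}^{i-1}\|_2^2\bigr).
\]
Under the uniform law the event is independent of $\sg$ and $\sg'$, and the other weight factors are bounded. So the event contributes at most $n^{-1+o(1)}\rho_{i-1}$, as required.

For the second assertion, inserting $x$ increases $\dim Z$ by one. A circuit that meets $x$ is a multiple of $x[\sS_i]-z$, where $z$ is a chain of $Y'$ with $\partial z=\partial x[\sS_i]$. Some connected component of $z$ has nonzero boundary, and therefore contains at least two outer faces of $x$. As $x$ is clean, the circuit has more than $\sqrt{\log n}$ simplices and is large. Hence $Z_0$ is unchanged.
\end{proof}

\begin{lem}\label{lem:halasz}
For every $\eta\in(0,1)$ there is $K$ such that the following holds for all fixed $i\ge2$ and $r$, and large $n$. If $Y$ is typical and $\rho_1\le1-\eta$, then the injective null maps of $\sL_{i,K}$ have mass at most $\rho_i/12$.
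\end{lem}

\begin{proof}
In $\sH_i$, fix everything except the non-root vertices of one piece $\sH_{i-1}$. By (E), uniformly in $\sg$, we get $\|\nu_\sg^i\|_\infty\le\langle\|\nu^{i-1}_{\sg'}\|_\infty\rangle+o(1)$. By induction and the Cauchy--Schwarz inequality, this is at most $\sqrt{\rho_1}+o(1)$. So the probability measure $\nu$ proportional to $\nu_\sg^i$ satisfies $\|\nu\|_2^2\le1-\eta/3$.

All these measures live on the subgroup of $Q$ generated by the faces. This group is finitely generated and torsion-free, so its dual is a torus. Write $|\cdot|$ for its Haar probability measure. Kneser's inequality \cite{Kn56} states that $|A+A'|\ge\min\{1,|A|+|A'|\}$ for nonempty compact subsets of a torus.

Put $g\coloneqq1-|\hat\nu|^2$ and $A_u\coloneqq\{g\le u\}$. Since $\int g\ge\eta/3$, we have $|A_{\eta/4}|<1$. For independent $X,X'$ with law $\nu$, we have $g(\chi)=\frac12\E|1-\chi(X-X')|^2$. Hence $\sqrt g$ is subadditive, and the $k$-fold sum of $A_u$ lies in $A_{k^2u}$. With $u=\eta/(4k^2)$, Kneser's inequality gives $|A_u|\le|A_{\eta/4}|/k\le2\|\nu\|_2^2/k$. Therefore
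\[
\int|\hat\nu|^K\le\bigl(2/k+(1-u)^{K/2-1}\bigr)\|\nu\|_2^2\le\|\nu\|_2^2/13
\]
for $k=52$ and $K$ large in terms of $\eta$.

Now place the trunk of $\sL_{i,K}$, with ports at $\sg_1,\dots,\sg_K$. By Fourier inversion, the null completions have mass at most
\[
\int\prod_{l=1}^K|\hat\nu^i_{\sg_l}|\le\frac1K\sum_{l=1}^K\int|\hat\nu^i_{\sg_l}|^K\le\frac{1+o(1)}{13K}\sum_{l=1}^K\|\nu^i_{\sg_l}\|_2^2.
\]
Averaging over the trunk with (E) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the probability in the theorem is at least $n^{-a_0}$ along a subsequence, for a positive integer $a_0$. We choose the parameters in the following order.
\begin{itemize}
\item Put $a\coloneqq a_0+d+1$ and $i\coloneqq8(a+1)$.
\item By Lemma~\ref{lem:rho1}(1), choose $\eta>0$, independent of $r$, such that every typical $Y$ with $s(Y)\le s_*-\dl$ has $\rho_1\le1-4\eta$.
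\item Choose $K$ by Lemma~\ref{lem:halasz}.
\item Choose $r$ and $L$ so that Lemma~\ref{lem:copies} holds for both $\sS_i$ and $\sL_{i,K}$.
\end{itemize}
Put $\pi_j(u)\coloneqq\P(b(Y)\ge j,\ \rho_1(Y)\le u)$. We derive incompatible bounds on $\pi_{2L}(1-3\eta)$.

\emph{Lower bound.} By Lemma~\ref{lem:copies}(2), with probability at least $n^{-a_0}/2$, the complex $Y$ is typical, has $\rho_1\le1-4\eta$, and contains a copy of $\sS_i$ in a cycle. By \eqref{eq:mecke} and Lemma~\ref{lem:rho1}(2),
\[
\E[\rho_i;\ \rho_1\le1-4\eta+n^{-1/2}]=\Omega(n^{-a_0-d}).
\]
Since $\rho_i$ is bounded, with probability at least $n^{-a}$ the complex is typical, $\rho_1\le1-4\eta+n^{-1/2}$ and $\rho_i\ge n^{-a}$. Now use the identity
\begin{equation}\label{eq:telescope}
\rho_i=n^{-i/2}+\sum_{l=1}^in^{-(i-l)/2}\bigl(\rho_l-n^{-1/2}\rho_{l-1}\bigr).
\end{equation}
It shows that for some $l\le i$, a set of such complexes of probability at least $n^{-a}/i$ satisfies $\rho_l-n^{-1/2}\rho_{l-1}\ge n^{-a}/(2i)$.

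For each $Y$ in this set, choose maps $x_1,\dots,x_{2L}$ of $\sS_l$ in turn. We require $x_k$ to be admissible and null for $Y$, and clean with respect to $Y'=Y+x_1+\dots+x_{k-1}$ and the set $U$ of vertices already used. By Lemma~\ref{lem:clean}, there are $\Omega(n^{|\sS_l|+d-a})$ choices at each step. Let $Y^*$ be the final complex. If it is typical, then $b(Y^*)\ge2L$ by Lemma~\ref{lem:clean}, and $\rho_1(Y^*)\le1-3\eta$ by Lemma~\ref{lem:rho1}(2).

The probability of $Y^*$ is at least $p^{2L|\sS_l|}$ times that of $Y$. Each $Y^*$ arises in $O(N^{2L})$ ways, because $x_k$ is determined within $Y^*$ by the image of one simplex. Hence
\begin{equation}\label{eq:lower}
\pi_{2L}(1-3\eta)=\Omega\bigl(n^{-a(2L+1)}\bigr).
\end{equation}

\emph{Upper bound.} Let $L<j\le2L$ and $u\le1-2\eta$, and put $u'\coloneqq u+2n^{-1/2}$. The inequalities below hold up to negligible terms, uniformly in $u$. Let $\cE$ be the event that $Y$ is typical, $b(Y)\ge j-1$ and $\rho_1(Y)\le u+n^{-1/2}$.

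In a typical complex with $b\ge j$, at least half of the copies of $\sL_{i,K}$ lie in cycles, by Lemma~\ref{lem:copies}(1). Deleting one of them decreases $b$ by at most one and changes $\rho_1$ by at most $n^{-1/2}$. So \eqref{eq:mecke} and Lemma~\ref{lem:halasz} give
\[
\pi_j(u)\le3\,\E[\text{mass of the injective null maps of }\sL_{i,K};\ \cE]\le\tfrac14\E[\rho_i;\cE].
\]
On $\cE$, inserting a clean admissible null map of $\sS_l$, with $Y'=Y$ and $U=\emptyset$, produces a complex that is either atypical or has $b\ge j$ and $\rho_1\le u'$. A typical complex has at most $\frac32N_{\sS_l}$ copies of $\sS_l$. Reading \eqref{eq:mecke} from right to left and using Lemma~\ref{lem:clean}, we obtain
\[
\E[\rho_l-n^{-1/2}\rho_{l-1};\cE]\le\tfrac32\pi_j(u')\qquad(1\le l\le i).
\]
With \eqref{eq:telescope}, these estimates yield
\[
\pi_j(u)\le\tfrac12\pi_j(u')+n^{-i/2}\pi_{j-1}(u').
\]
Iterating $\lceil\log^2n\rceil$ times gives $\pi_j(u)\le2n^{-i/2}\pi_{j-1}(u+n^{-1/3})$ whenever $u+n^{-1/3}\le1-2\eta$. We apply this for $j=2L,\dots,L+1$ and conclude that
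\[
\pi_{2L}(1-3\eta)=O(n^{-iL/2})=O\bigl(n^{-4(a+1)L}\bigr).
\]
This contradicts \eqref{eq:lower}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cover}}

We use the following lemma, whose proof is in Section~\ref{ssec:hall}.

\begin{lem}\label{lem:hall}
Let $\lm_n\to\lm_*$.
\begin{enumerate}
\item For every $\eps>0$, w.o.p.\ every $X\subset Y$ has $|\Gamma(X)|\ge|X|-\eps N$.
\item For every $\dl>0$ there is $\eta>0$ such that, w.o.p., every $X\subset\core(Y)$ with $\dl N\le|X|\le(\mu_*-\dl)N$ has $|\Gamma(X)|\ge|X|+\eta N$.
\end{enumerate}
\end{lem}

Our aim is to find in $X\coloneqq\supp W$ a set of linear size with almost as many simplices as faces. It is essential that the constants $C$ below do not depend on $L$. We assume the bounds of Lemma~\ref{lem:conc}(1).

\emph{Step 1: colours.} An integral basis of $W$ defines a cycle $(z_\tau)$ with values in $\Z^L$ and support $X$. Fewer than $L$ values are taken on more than $|X|/L$ simplices of $X$, so these values lie in a hyperplane. Every nonzero cycle of $W$ has more than $\dl_0N$ simplices. Hence more than $\dl_0N$ simplices of $X$ carry a value that is taken at most $|X|/L$ times.

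For $\theta$ uniform on $[0,1]^L$, give $\tau\in X$ the colour $c(\tau)\coloneqq\lfloor L\,\theta\cdot z_\tau\rfloor\bmod L$. Two different values receive the same colour with probability at most $2/L$. By Markov's inequality, we can fix $\theta$ so that at least $\dl_0N/2$ simplices lie in colour classes of size at most $6|X|/L$. Call them \emph{rare}. If a face lies in $k$ simplices of $X$, with colours $c_1,\dots,c_k$, then
\begin{equation}\label{eq:relation}
\pm c_1\pm\dots\pm c_k\equiv j\pmod L\quad\text{for some signs and some }|j|\le k.
\end{equation}
Let $D_c$ be the set of faces of the simplices of colour $c$, and put $m_c\coloneqq|D_c|/N$. Then $\sum_cm_c\le C$.

\emph{Step 2: weak regularity.} A partition of the $(d-2)$-simplices divides the faces into \emph{cells}, according to the multiset of classes of their $d$ subsets of size $d-1$. We claim that there is a partition into $O_L(1)$ classes such that refining it by any $d$ sets changes each conditional density $\E[\1_{D_c}\mid\text{cell}]$ by at most $L^{-d-1}$ in $L^2$. Indeed, each refinement violating this increases the sum of the squared norms of the densities by at least $L^{-2d-2}$, and that sum is at most $L$.

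Put $\omega_c\coloneqq\max\{\E[\1_{D_c}\mid\text{cell}],1/L\}$ and $f_c\coloneqq\1_{D_c}/\omega_c$. There are only $e^{o(N)}$ possibilities for $\omega=(\omega_c)$, and
\begin{equation}\label{eq:omega}
\sum_{\sg,c}\omega_c(\sg)\le CN.
\end{equation}
Let $\sg$ be a uniform ordered face with subsets $\zeta_1,\dots,\zeta_d$ of size $d-1$. For functions $a_1,\dots,a_d$ with values in $[0,1]$,
\[
\E\Bigl[f_c(\sg)\prod_ia_i(\zeta_i)\Bigr]\le\E\Bigl[\prod_ia_i(\zeta_i)\Bigr]+L^{-d}.
\]
For indicators, this follows by conditioning on the refined cell. The general case follows by linearity in each $a_i$.

Next let $\sg_0,\dots,\sg_d$ be the faces of a uniform ordered simplex. Once the vertex opposite $\sg_j$ is fixed, each other face is a function of one $(d-1)$-subset of $\sg_j$. We can therefore remove the factors $f_c(\sg_j)\le L$ one at a time, which gives
\[
\E\Bigl[\1_{D_c}(\sg_0)\prod_{j=1}^df_c(\sg_j)\Bigr]\le m_c+\frac dL+o(1).
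\]
For a simplex $\tau$ with all faces in $D_c$, define
\[
y(\tau,c)\coloneqq\frac{\sum_{\sg\subset\tau}\omega_c(\sg)}{\prod_{\sg\subset\tau}\omega_c(\sg)}+m_c^{-1/d},
\]
and put $y(\tau,c)\coloneqq0$ otherwise. The preceding estimate and \eqref{eq:KK} show that, for large $n$,
\begin{equation}\label{eq:y}
p\sum_{\tau,c}y(\tau,c)\le CN,
\end{equation}
where $\tau$ runs over all $M$ simplices.

\emph{Step 3: first moment.} At each face $\sg$, list the colours $c_1,\dots,c_k$ of the simplices of $X$ containing it, in such a way that $\omega_{c_k}(\sg)$ is smallest. Give the list the weight $\prod_{j<k}\omega_{c_j}(\sg)/k!$, and give the empty list weight one. Let $\mathrm{wt}$ be the product of these weights over all faces.

By \eqref{eq:relation}, the last colour has at most $2^k(2k+1)\le6^k$ possible values once the others are given. So the weights of all possible lists at $\sg$ sum to at most $\exp(6\sum_c\omega_c(\sg))$. The lists determine the sets $D_c$, and together with $\omega$ they determine $y$. Summing over the choices that satisfy \eqref{eq:relation}, \eqref{eq:omega} and \eqref{eq:y}, we get
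\[
\E\sum_{\omega,\ \text{lists}}\mathrm{wt}\prod_{\tau\in Y}\Bigl(1+\sum_cy(\tau,c)\Bigr)\le e^{CN}.
\]
By Markov's inequality, w.o.p.\ and simultaneously for all $W$,
\begin{equation}\label{eq:firstmoment}
\mathrm{wt}\prod_{\tau\in X}y(\tau,c(\tau))\le e^{CN}.
\end{equation}

For $\sg\subset\tau\in X$, put $h(\sg,\tau)\coloneqq-\log\omega_{c(\tau)}(\sg)\in[0,\log L]$, and define
\[
u(\sg)\coloneqq\max_{\tau\supset\sg}h(\sg,\tau),\qquad h(\tau)\coloneqq\min_{\sg\subset\tau}h(\sg,\tau),\qquad H(\tau)\coloneqq\sum_{\sg\subset\tau}h(\sg,\tau).
\]
Since $\prod_\sg\deg(\sg)!\le e^{CN}$, we have $\log\mathrm{wt}\ge\sum_\sg u(\sg)-\sum_\tau H(\tau)-CN$. Also, $\log y(\tau,c(\tau))$ is at least both $H(\tau)-h(\tau)$ and $-d^{-1}\log m_{c(\tau)}$. Thus \eqref{eq:firstmoment} implies
\begin{equation}\label{eq:entropy}
\Bigl[\sum_{\sg\in\Gamma(X)}u(\sg)-\sum_{\tau\in X}h(\tau)\Bigr]+\sum_{\tau\in X}\Bigl(\frac1d\log\frac1{m_{c(\tau)}}-H(\tau)\Bigr)_+\le CN.
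\end{equation}

\emph{Step 4: level sets.} Put $X_t\coloneqq\{\tau\colon h(\tau)>t\}$ and $\Gamma_t\coloneqq\{\sg\colon u(\sg)>t\}$, so that $\Gamma(X_t)\subset\Gamma_t$. The bracket in \eqref{eq:entropy} equals $\int_0^{\log L}(|\Gamma_t|-|X_t|)\,dt$. By Lemma~\ref{lem:hall}(1), the integrand is at least $-N/\log L$. Hence both terms of \eqref{eq:entropy} are at most $CN$.

A rare simplex has $m_{c(\tau)}\le C/L$. For large $L$, the bound on the second term shows that at least $\dl_0N/4$ simplices have $H(\tau)\ge(\log L)/(2d)$. Each of them has a face with $u(\sg)\ge T\coloneqq(\log L)/(2d(d+1))$. Since $\sum_\sg\deg(\sg)^2\le CN$, the Cauchy--Schwarz inequality gives $|\Gamma_t|\ge\dl_1N$ for all $t<T$, where $\dl_1>0$ depends only on $d$.

The bound on the first term gives some $t<T$ with $|\Gamma_t|-|X_t|\le CN/T$. For large $L$, this set $X_t\subset\core(Y)$ satisfies
\[
|X_t|\ge\dl_1N/2\quad\text{and}\quad|\Gamma(X_t)|\le|X_t|+CN/T.
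\]
Apply Lemma~\ref{lem:hall}(2) with $\min\{\dl,\dl_1/2\}$, and take $L$ so large that $C/T<\eta$. Then $|X|\ge|X_t|\ge(\mu_*-\dl)N$.\qed

\subsection{Proof of Lemma~\ref{lem:hall}}\label{ssec:hall}

For (1), note that $|X|-|\Gamma(X)|\le\beta_d(Y)$. Each simplex changes $\beta_d$ by at most one, so Theorem~\ref{thm:LP} gives $\E\beta_d(Y)=o(N)$. Now apply Lemma~\ref{lem:conc}(2).

For (2), we need the following result of Bordenave, Lelarge and Salez \cite{BLS13}. Suppose that bipartite graphs converge locally to the unimodular Galton--Watson tree whose two degree distributions have generating functions $F,G$ and finite means. Then the proportion of vertices of the first class missed by a maximum matching converges to the maximum over $x\in[0,1]$ of
\begin{equation}\label{eq:BLS}
\Phi(x)=F\Bigl(1-\frac{G'(x)}{G'(1)}\Bigr)-\frac{F'(1)}{G'(1)}\bigl(1-G(x)-(1-x)G'(x)\bigr).
\end{equation}

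We may assume $\dl<\mu_*/2$. Define
\[
f_r(Y)\coloneqq\min_{X\subset R^r(Y)}\Bigl\{|\Gamma(X)|-|X|+\operatorname{dist}\bigl(|X|,[\dl N,(\mu_*-\dl)N]\bigr)\Bigr\}.
\]
Lemma~\ref{lem:conc}(2) applies to $f_r$, so it suffices to show that $\liminf\E f_r/N>0$ for some $r$. Suppose not. Then along a subsequence, with $r=r_n\to\infty$ as slowly as we wish, w.h.p.\ the complex $A\coloneqq R^{r_n}(Y)$ contains a set $X$ with
\begin{equation}\label{eq:tight}
(\dl-o(1))N\le|X|\le(\mu_*-\dl+o(1))N\quad\text{and}\quad|\Gamma(X)|\le|X|+o(N).
\end{equation}
We show that $X$ is almost disconnected from the rest of $A$, and then that this is impossible.

\emph{Step 1: the matching formula.} In the Poisson $d$-tree, a face lies in a Poisson$(\vartheta)$ number of simplices whose other faces are anchored for all $r$. It survives the pruning if this number is at least two. So the incidence graph of $\Gamma(A)$ and $A$ converges locally in probability to the tree with
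\[
F(x)=\frac{e^{\vartheta x}-1-\vartheta x}{e^\vartheta-1-\vartheta}\quad\text{and}\quad G(x)=x^{d+1}.
\]
By \eqref{eq:crit}, both classes have size $(\mu_*+o(1))N$, and $F'(1)=d+1$. The function \eqref{eq:BLS} satisfies $\Phi(0)=\Phi(1)=0$ and
\[
\Phi'(x)=\frac{d(d+1)x^{d-1}}\alpha\bigl(1-e^{-\lm_*(\alpha x)^d}-\alpha x\bigr).
\]
The last factor is negative for small $x>0$ and has at most two positive zeros. One is $x=1$, and by Rolle's theorem the other lies in $(0,1)$. Hence $\Phi<0$ on $(0,1)$. This calculation also confirms that $\alpha=\alpha(\lm_*)$.

\emph{Step 2: a perturbation.} Independently, keep each vertex of the incidence graph with probability $(1-\eps)^k$, where $k$ is its degree. The remaining graph converges to a tree of the same kind, with
\[
F_\eps(x)=\frac{F((1-\eps)(a+(1-a)x))}{F(1-\eps)}\quad\text{and}\quad G_\eps(x)=(a'+(1-a')x)^{d+1},
\]
where $a=1-(1-\eps)^{d+1}$ and $a'=1-(1-\eps)F'(1-\eps)/F'(1)$. Each class loses a proportion $(d+1)\eps+O(\eps^2)$, so $F_\eps'(1)/G_\eps'(1)=1+O(\eps^2)$. Moreover, $F_\eps(0)$, $G_\eps(0)$ and $G'_\eps(0)$ are $O(\eps^2)$. The corresponding function $\Phi_\eps$ is therefore $O(\eps^2)$ at both endpoints. Since it is smooth in $(\eps,x)$,
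\[
\Phi_\eps(x)\le\Phi(x)+C\eps\min\{x,1-x\}+C\eps^2.
\]
By Step~1, $\max\Phi_\eps=o(\eps)$ as $\eps\to0$. So a maximum matching of the remaining graph misses $(o(\eps)+o(1))N$ vertices of each class.

The number of unmatched simplices is at least the number of kept elements of $X$ minus the number of kept elements of $\Gamma(X)$. Averaging over the deletions gives
\[
|X|(1-\eps)^{d+1}-\sum_{\sg\in\Gamma(X)}(1-\eps)^{\deg_A(\sg)}\le(o(\eps)+o(1))N.
\]
Expand in $\eps$, use \eqref{eq:tight} and Lemma~\ref{lem:conc}(1), and let $\eps\to0$ after $n\to\infty$. We obtain
\[
\sum_{\sg\in\Gamma(X)}\deg_A(\sg)-(d+1)|X|=o(N).
\]
Colour the faces of $\Gamma(X)$ red and all other faces blue. The last estimate says that only $o(N)$ simplices of $A$ are \emph{mixed}, that is, have faces of both colours.

\emph{Step 3: sprinkling.} We argue as in \cite{AKS82}. Put $Y'\coloneqq Y(\lm_n-\eps)$ and $A'\coloneqq R^{r_n}(Y')\subset A$. Here $\eps>0$ is fixed and so small that $|A\setminus A'|\le\dl N/3$ w.h.p. By \eqref{eq:tight} and Lemma~\ref{lem:conc}(1), each colour occurs on $\Omega(N)$ faces of $\Gamma(A')$.

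The local limit of $A'$ is infinite, so $A'$ has $o(N)$ components. This remains true after deleting $o(N)$ simplices. A colouring of $\Gamma(A')$ is determined by its mixed simplices and by one colour for each component of the incidence graph that remains without them. Hence there are only $e^{o(N)}$ colourings with $o(N)$ mixed simplices in $A'$.

Fix such a colouring in which both colours occur $\Omega(N)$ times. There are $\Omega(n^{2d})$ disjoint pairs of a red face $\sg$ and a blue face $\sg'$. By Lemma~\ref{lem:conc}(3), for each pair there are $\Omega(n^d)$ sets $U$ of $d$ further vertices such that every face in $\sg\cup\sg'\cup U$ meeting $U$ belongs to $\Gamma(A')$. Replacing vertices one at a time gives a path of $2d$ simplices from $\sg$ through $U$ to $\sg'$, and one of these is mixed. Each simplex arises $O(n^{2d-1})$ times in this way. So there are $\Omega(n^{d+1})$ mixed simplices with all faces in $\Gamma(A')$.

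Given $Y'$, those outside $Y'$ belong to $Y$ independently with probability at least $\eps/n$. Those that do also belong to $A$, because all their faces lie in simplices of $A'$. With probability $1-e^{-\Omega(N)}$, then, $A$ has $\Omega(N)$ mixed simplices. A union bound over the $e^{o(N)}$ colourings contradicts Step~2.\qed

\end{document}
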